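\documentclass[a4paper]{amsart}

\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SSp}{\mathbb{S}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\KM}{\mathrm{K}^{\mathrm{M}}}
\newcommand{\KMW}{\mathrm{K}^{\mathrm{MW}}}
\newcommand{\coh}{\mathrm{H}}
\newcommand{\struct}{\mathcal{O}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\avg}{\operatorname*{avg}}

\begin{document}

\title[The Bass--Tate conjecture for surfaces]{The Bass--Tate conjecture for surfaces over a finite field}
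\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the third Milnor $\mathrm{K}$-group of a field of transcendence degree two over a finite field is torsion, and that the higher Milnor $\mathrm{K}$-groups vanish. This answers a question of Bass and Tate in its first open case in positive characteristic. It follows that $\coh^3(X,\Z(3))$ is finite for every smooth projective surface $X$ over a finite field, as Parshin's conjecture predicts. We also obtain vanishing results for stable $\A^1$-homotopy groups of the sphere and of curves. The proof averages Steinberg relations over the $\F_q$-points of a space of maps from a surface to the six-dimensional quadric.
\end{abstract}

\maketitle

\section{Introduction}

H.~Bass and J.~Tate studied the Milnor $\mathrm{K}$-groups of global fields. In positive characteristic they obtained the following.

\begin{theorem}[{\cite[Chapter~II]{BT73}}] \label{thm:BT}
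Let $F$ be the function field of a smooth projective curve over a finite field. Then $\KM_2(F)$ is torsion, the kernel of the tame symbol is finite, and $\KM_n(F)=0$ for $n\ge 3$.
\end{theorem}

If $t_1,\hdots,t_d$ is a transcendence basis of a field $F$ over $\F_p$, then the symbol $\{t_1,\hdots,t_d\}$ has infinite order. Bass and Tate asked whether $\KM_n(F)$ is torsion for all $n>d$ \cite[Chapter~I, \S5]{BT73}. The expected positive answer is known as the Bass--Tate conjecture. We prove it for $d=2$, together with the analogues of the other statements of Theorem~\ref{thm:BT}.

\begin{theorem}[Theorems~\ref{thm:main} and~\ref{thm:integral}] \label{thm:intro}
Let $F$ be a field of transcendence degree at most two over $\F_p$. Then $\KM_3(F)$ is torsion and $\KM_n(F)=0$ for $n\ge 4$.

If $F$ is the function field of a smooth projective surface $X$ over a finite field, then the groups
\[
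\coh^3(X,\Z(3)) \quad\text{and}\quad \ker\Big[\KM_3(F)\to \bigoplus_{x\in X^{(1)}}\KM_2(\kappa(x))\Big]
\]
are finite.
\end{theorem}

The Bass--Tate conjecture in characteristic $p$ follows from Parshin's conjecture that the higher $\mathrm{K}$-groups of a smooth projective variety over a finite field are torsion. T.~Geisser \cite{Ge98} derived both from the conjectures of Tate and Beilinson on algebraic cycles. The closest unconditional results that we know are due to C.~Soul\'e \cite{So84} and B.~Kahn \cite{Ka03}. They use the eigenvalues of Frobenius on a Chow motive that is built from curves or is finite dimensional, and so they cover, for instance, surfaces dominated by a product of curves. Finite dimensionality is not known for an arbitrary surface, and we make no assumption on the motive. A proof of Parshin's conjecture was claimed in \cite{Pre20}; later work treats that conjecture as open \cite{GKR26,HS26}, and we do not use it.

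By a theorem of F.~Morel \cite{Mor12}, the zeroth stable $\A^1$-homotopy sheaves of the sphere spectrum are the Milnor--Witt sheaves $\KMW_n$. For a smooth curve $C$ over an infinite perfect field $K$, A.~Ananyevskiy \cite{An18} expressed $[\SSp,\Sigma^l_\Gm\Sigma^\infty_{\mathrm T}C_+]$ as the cokernel in a two term complex that starts with a subgroup of the twisted group $\KMW_{l+1}(K(C))$. Theorem~\ref{thm:intro} controls that first term when $K$ has transcendence degree one and $l\ge 2$. It thereby reaches the next homotopy group of the curve.

\begin{corollary} \label{cor:homotopy}
\begin{enumerate}
\item Let $F$ be as in Theorem~\ref{thm:intro} and let $p\neq 2$. Then $\KMW_3(F)$ is torsion and $\KMW_n(F)=0$ for $n\ge 4$.
\item Let $C$ be a smooth projective curve over a perfect field $K$ of transcendence degree at most one over $\F_p$. Then $[\SSp[1],\Sigma^l_\Gm\Sigma^\infty_{\mathrm T}C_+]$ is torsion for $l\ge 2$.
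\end{enumerate}
\end{corollary}

There is also a consequence in every dimension. For a smooth $d$-dimensional variety $X$ and $j\ge1$, the higher Chow groups $\mathrm{CH}^{d+j}(X,i)$ with $i\le j+1$ are supported on points and curves (cf.\ \cite{KY13}). The group with $i=j+2$ is the first to receive classes from surfaces.

\begin{corollary} \label{cor:chow}
Let $X$ be a smooth variety of dimension $d$ over a finite field. Then $\mathrm{CH}^{d+j}(X,j+2)$ is torsion for every $j\ge 1$.
\end{corollary}

We outline the proof. Let $\lambda$ be a real-valued homomorphism on $\KM_3$, and let $V$ be a finite dimensional space of functions. An identity
\[
y_1y_{-1}+y_2y_{-2}+y_3y_{-3}+y_4y_{-4}=0,\qquad y_i\in V,
\]
expresses $\lambda\{y_1,y_2,y_3\}$ through $31$ other values of $\lambda$ on symbols with entries in $V$. Over $\F_q$ there are only finitely many such values. We average over the identities with given $y_1,y_2,y_3$ and iterate. After a bounded number of steps one entry of each symbol is equidistributed in $\PP(V)$. So the largest value, suitably normalized, is at most $O(q^{-1/2})$ times itself, and it vanishes for large $q$.

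For this to work, the variety of identities has to be smooth over the space of triples. This holds when five of the $y_i$ generate $V\cdot V$ over $V$. On a surface one has $\dim V\cdot V\approx 4\dim V$, which leaves just enough room. The corresponding count fails for $\KM_{d+1}$ when $d\ge 3$. We do not prove the conjecture in that range, and we prove nothing in characteristic zero.

The idea of killing real cohomology by averaging on a finite complex with $q$ large goes back to H.~Garland \cite{Ga73}. The tangent space argument in Lemma~\ref{lm:saturated} is modelled on the theory of free rational curves \cite{KMM92}.

Section~2 treats the geometry of the variety of identities, and Section~3 contains the averaging argument. In Section~4 we construct identities with the required smoothness. Section~5 proves the results stated above. The point counting estimate that we need is in the Appendix.

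\begin{notation}
The following conventions are in force throughout.
\begin{itemize}
\item $k$ is an algebraic closure of $\F_p$, and $q$ is a power of $p$.
\item For $k$-subspaces $V,V'$ of a ring, $V\cdot V'$ is the span of the products. Angle brackets denote linear span, and $\PP(V)$ is the space of lines in $V$.
\item $\avg$ is the mean over a nonempty finite set, and $\|\phi\|$ is the maximum of $|\phi|$.
\item $\coh^i(X,\Z(n))=\mathrm{CH}^n(X,2n-i)$ is motivic cohomology, and $[-,-]$ denotes morphisms in the stable motivic homotopy category $\SH(K)$.
\end{itemize}
We use freely that symbols are alternating modulo torsion, that a symbol with an entry in $k^*$ is torsion, and that $\KM_n(F)\to\KM_n(E)$ has torsion kernel for every field extension $E/F$. The last fact follows from specialization and transfer.
\end{notation}

\section{Regular frames}

In this section we introduce the variety that parametrizes our relations and prove the geometric statement behind equidistribution. Fix a field $E\supset k$ and a $k$-subspace $V\subset E$ with $2\le \dim V<\infty$. We regard $V$ and $V\cdot V$ as affine spaces.

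\begin{definition} \label{def:frame}
A \textit{frame} in $V$ is a tuple $y=(y_i)$ of nonzero elements of $V$, indexed by $i\in\{\pm1,\hdots,\pm4\}$, such that
\[
Q(y)=y_1y_{-1}+y_2y_{-2}+y_3y_{-3}+y_4y_{-4}=0.
\]
It is \textit{regular} if
\[
\langle y_i,\,y_j,\,y_l,\,y_m,\,\sigma y_{-l}+\tau y_{-m}\rangle\cdot V=V\cdot V
\]
for all indices $i,j,l,m$ with distinct absolute values and all $(\sigma:\tau)\in\PP^1$.

Since $\PP^1$ is proper, the regular frames form an open subscheme $U$ of the zero scheme of $Q\colon V^{\oplus8}\to V\cdot V$. It is stable under signed permutations of the indices. Put
\[
\pi\colon U\to V^{\oplus 3},\quad \pi(y)=(y_1,y_2,y_3),\qquad r=5\dim V-\dim V\cdot V.
\]
For $|l|\neq|m|$ let $e_{lm}(\tau)$ be the substitution
\[
y_l\mapsto y_l+\tau y_m,\qquad y_{-m}\mapsto y_{-m}-\tau y_{-l},
\]
which leaves the other entries unchanged. This is an action of $\mathbb{G}_a$ on $V^{\oplus 8}$ that preserves $Q$.
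\end{definition}

\begin{lemma} \label{lm:smooth}
The morphism $\pi$ is smooth of relative dimension $r$. Let $y$ be a geometric point of $U$, and let $T$ be the space of tangent vectors $\dot y$ to $U$ at $y$ with $\dot y_1=\dot y_2=0$. Then for every $(\sigma,\tau)\neq(0,0)$ the map
\[
T\to V,\qquad \dot y\mapsto \sigma\dot y_3+\tau\dot y_4,
\]
is surjective.
\end{lemma}
\begin{proof}
The differential of $Q$ with respect to $y_{-1},y_{-2},y_{-3},y_{-4},y_4$ has image $\langle y_1,y_2,y_3,y_4,y_{-4}\rangle\cdot V=V\cdot V$. The Jacobian criterion gives the first statement.

For the second, choose $\dot y_3,\dot y_4$ with the prescribed value of $\sigma\dot y_3+\tau\dot y_4$. We are still free to choose $\dot y_{-1},\hdots,\dot y_{-4}$, and to add $(\tau v,-\sigma v)$ to $(\dot y_3,\dot y_4)$ for any $v\in V$. These choices change $dQ(\dot y)$ by an arbitrary element of $\langle y_1,y_2,y_3,y_4,\tau y_{-3}-\sigma y_{-4}\rangle\cdot V=V\cdot V$. So we can arrange $dQ(\dot y)=0$.
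\end{proof}

\begin{lemma} \label{lm:lines}
Let $Y$ and $Z$ be integral varieties over an algebraically closed field $K$, and let $Z\to Y$ be dominant. Let $\epsilon\colon Y\times\PP^1\to\PP^n$ be a smooth morphism that maps each $\{y\}\times\PP^1$ isomorphically onto a line. Then the composition $Z\times\PP^1\to\PP^n$ is dominant with geometrically irreducible generic fiber.
\end{lemma}
\begin{proof}
Dominance is clear. We must show that the separable closure $L$ of $K(\PP^n)$ in $K(Z\times\PP^1)$ equals $K(\PP^n)$.

Choose an \'etale morphism $Y'\to Y$ such that $K(Y')$ is the separable closure of $K(Y)$ in $K(Z)$. Then $K(Y'\times\PP^1)$ is separably closed in $K(Z\times\PP^1)$, so it contains $L$. Let $\nu\colon P\to\PP^n$ be the normalization in $L$. The variety $Y'\times\PP^1$ is normal, so its smooth morphism to $\PP^n$ factors through $P$.

The base change of $\nu$ to $Y'\times\PP^1$ is finite, has normal source, and has a section. This section is an irreducible component of the source, hence a connected component. By flat descent, $\nu$ is \'etale along the image of $Y'\times\PP^1$.

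Thus some line $\ell\subset\PP^n$ has a lift $\ell'$ inside the \'etale locus of $\nu$, and $\ell'$ is open and closed in $\nu^{-1}(\ell)$. The preimage of a line under a finite surjection from an irreducible variety to $\PP^n$ is connected \cite[Th\'eor\`eme~7.1]{J83}. Hence $\nu^{-1}(\ell)=\ell'$, and $\nu$ has degree one.
\end{proof}

\begin{definition}
A \textit{family} is a morphism $f\colon Z\to U$ with $Z$ geometrically integral. It is \textit{invariant} if the closure of $f(Z)$ in $V^{\oplus8}$ is stable under $e_{34}$. By Lemma~\ref{lm:smooth} every family satisfies
\[
\dim f(Z)\le\dim\pi f(Z)+r.
\]
We call it \textit{saturated} if equality holds.
\end{definition}

\begin{lemma} \label{lm:saturated}
Let $f\colon Z\to U$ be an invariant saturated family. Let $N\subset V^{\oplus 2}$ be the closure of the image of $Z$ under $(y_1,y_2)$, and let $Z_1$ be an irreducible component of the geometric generic fiber of $Z\to N$. Then the rational map
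\[
Z_1\times\A^1\dashrightarrow\PP(V),\qquad (z,\tau)\mapsto f(z)_3+\tau f(z)_4,
\]
is dominant with geometrically irreducible generic fiber.
\end{lemma}
\begin{proof}
We work over an algebraic closure $K$ of $k(N)$. The fiber $U_K$ of $U\to V^{\oplus2}$ is smooth of dimension $\dim V+r$. Let $Y_1\subset U_K$ be the closure of $f(Z_1)$, and let $\Sigma_1\subset V_K$ be the closure of the image of $Y_1$ under $y_3$. Give $Z_1,Y_1,\Sigma_1$ their reduced structures.

The components of the geometric generic fiber of $Z\to N$ are conjugate. Hence $Y_1$ and $\Sigma_1$ are components of the geometric generic fibers of the closures of $f(Z)$ and $\pi f(Z)$. By saturation $\dim Y_1=\dim\Sigma_1+r$. In other words, $Y_1\subset U_K$ and $\Sigma_1\subset V_K$ have the same codimension $c$. By invariance and the connectedness of $\mathbb{G}_a$, we have $y_3+\tau y_4\in\Sigma_1$ for all $y\in Y_1$ and all $\tau$.

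Choose a smooth point $y\in Y_1(K)$ such that $y_3$ is a smooth point of $\Sigma_1$. Let $T_1\subset T$ be the tangent spaces of $Y_1$ and $U_K$ at $y$. By Lemma~\ref{lm:smooth}, the formula $\dot y\mapsto\sigma\dot y_3+\tau\dot y_4$ defines a surjection of sheaves on $\PP^1_K$,
\[
T\otimes\struct\to V_K\otimes\struct(1).
\]
Let $\mathcal N$ be the cokernel of its restriction to $T_1\otimes\struct$. At a general point $(1:\tau)$ the image of $T_1$ lies in the tangent space of $\Sigma_1$ at a smooth point, so $\mathcal N$ has rank at least $c$. On the other hand, $\mathcal N$ is a quotient of $(T/T_1)\otimes\struct\cong\struct^{\oplus c}$. Therefore $\mathcal N\cong\struct^{\oplus c}$. Since $\mathcal N$ is also a quotient of $V_K\otimes\struct(1)$, we get $c=0$.

So $Y_1$ is open in $U_K$. By Lemma~\ref{lm:smooth} the locus $\sigma y_3+\tau y_4=0$ in $Y_1\times\PP^1$ is empty or has codimension $\dim V\ge2$. Hence $y_3$ and $y_4$ are linearly independent on a dense open subset $Y\subset Y_1$. The same lemma shows that $\sigma y_3+\tau y_4$ defines a smooth morphism $Y\times\PP^1\to\PP(V_K)$. Now apply Lemma~\ref{lm:lines} to the preimage of $Y$ in $Z_1$.
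\end{proof}

\section{Averaging over a finite field}

In this section we show that regular frames force certain symbols to be torsion. We keep $E$ and $V$. After choosing bases, the multiplication $V\times V\to V\cdot V$ is defined over a finite field, and so is $U$. Below, $\F_q$ runs over the finite extensions of that field. Put $P_q=\PP(V)(\F_q)$. We view a function on $P_q^3$ as a function of three vectors in $V(\F_q)$, equal to zero if one of them is zero.

For alternating real functions $g$ on $P_q^2$ and $\phi$ on $P_q^3$ put
\begin{align*}
\delta g(a,b,c)&=g(b,c)-g(a,c)+g(a,b),\\
\delta\phi(a,b,c,d)&=\phi(b,c,d)-\phi(a,c,d)+\phi(a,b,d)-\phi(a,b,c).
\end{align*}
We study the condition
\begin{equation} \label{eq:relation}
\sum_{\pm}\delta\phi(y_{\pm1},y_{\pm2},y_{\pm3},y_{\pm4})=0\qquad\text{for all } y\in U(\F_q),
\end{equation}
where the sum is over the $16$ choices of signs. There are $32$ sets $\{i,j,l\}$ of indices with distinct absolute values. Each occurs twice in the sum, with the same sign. So \eqref{eq:relation} expresses $\phi(y_1,y_2,y_3)$ as a signed sum of the other $31$ values $\phi(y_i,y_j,y_l)$.

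For a family $f\colon Z\to U$ over $\F_q$ put
\[
A(f)=\avg_{z\in Z(\F_q),\ \tau\in\F_q}\phi\big(f(z)_1,\ f(z)_2,\ f(z)_3+\tau f(z)_4\big).
\]
We use the language of bounded complexity explained in the Appendix. Implied constants depend only on $V$ and on the complexity of the given family, and never on $q$ or $\phi$. We assume that $q$ is large in terms of these data, so that our geometrically integral varieties have $\F_q$-points.

\begin{lemma} \label{lm:expand}
Let $\phi$ be alternating and satisfy \eqref{eq:relation}, and let $f\colon Z\to U$ be a family over $\F_q$. Then there are invariant families $f_1,\hdots,f_{31}$ over $\F_q$ of bounded complexity, each with image of dimension $\dim\pi f(Z)+r$, such that
\[
\avg_{Z(\F_q)}\phi\circ\pi f=\sum_{\nu=1}^{31}\pm A(f_\nu)+O(q^{-1/2})\|\phi\|.
\]
\end{lemma}
\begin{proof}
Let $\Gamma\subset U\times_{V^{\oplus3}}U$ consist of the pairs $(y',y)$ such that $y$ lies in the connected component of $\pi^{-1}\pi(y')$ containing $y'$. This is an open subscheme \cite[15.6.5]{EGA}. Its first projection is smooth, with geometrically irreducible fibers of dimension $r$. Put
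\[
Z'=\{(z,y)\mid (f(z),y)\in\Gamma\},\qquad f'(z,y)=y.
\]
Then $f'$ is a family of bounded complexity, and $\dim f'(Z')=\dim\pi f(Z)+r$. Apply Lemma~\ref{lm:count} to $Z'\to Z$, and then apply \eqref{eq:relation}. We obtain
\[
\avg_{Z(\F_q)}\phi\circ\pi f=\sum_{\{i,j,l\}\neq\{1,2,3\}}\pm\avg_{(z,y)\in Z'(\F_q)}\phi(y_i,y_j,y_l)+O(q^{-1/2})\|\phi\|.
\]

Fix one of these $31$ sets, and let $m\in\{1,2,3,4\}$ be the absolute value missing from it. If $m=4$, the set contains a negative index, which we label $l$. If $m\neq4$, it contains $4$ or $-4$, which we label $l$. In both cases $e_{lm}(\tau)$ fixes $y_1,y_2,y_3$.

Let $Z''\subset Z'\times\A^1$ be the dense open subset where $e_{lm}(\tau)y\in U$. For fixed $y$ the admissible $\tau$ form a connected set containing $0$. So $y$ and $e_{lm}(\tau)y$ lie in the same component of a fiber of $\pi$, and
\[
(z,y,\tau)\mapsto(z,e_{lm}(\tau)y,-\tau)
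\]
is an involution of $Z''$. It follows that the closure of $f'(Z')$ is stable under $e_{lm}$. It also follows that $\phi(y_i,y_j,y_l)$ and $\phi(y_i,y_j,y_l+\tau y_m)$ have the same mean on $Z''(\F_q)$. The complement of $Z''$ contains a proportion $O(1/q)$ of the points of $Z'\times\A^1$.

Let $f_\nu$ be the composition of $f'$ with the signed permutation that moves the entries $i,j,l,m$ to the positions $1,2,3,4$. Then $f_\nu$ is invariant, and the mean of $\phi(y_i,y_j,y_l)$ on $Z'(\F_q)$ equals $A(f_\nu)+O(1/q)\|\phi\|$.
\end{proof}

\begin{lemma} \label{lm:contract}
There is a constant $C$, depending only on $V$, with the following property. Let $\phi$ be an alternating function on $P_q^3$ that satisfies \eqref{eq:relation}, and suppose that $\avg_{c\in P_q}\phi(a,b,c)=0$ for all $a,b$. Then
\[
|\phi(\pi(y))|\le Cq^{-1/2}\|\phi\|\qquad\text{for all } y\in U(\F_q).
\]
\end{lemma}
\begin{proof}
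We may assume that $q$ is large. Let $f\colon Z\to U$ be an invariant family over $\F_q$.

Suppose first that $f$ is saturated. The conclusion of Lemma~\ref{lm:saturated} spreads out to a dense open subset $N^\circ\subset N$ of bounded complexity. We may assume that the fibers $Z_{a,b}$ over $N^\circ$ have pure dimension $\dim Z-\dim N$. For $(a,b)\in N^\circ(\F_q)$ apply Lemma~\ref{lm:count} to the map $Z_{a,b}\times\A^1\dashrightarrow\PP(V)$, on the locus $y_3+\tau y_4\neq0$, and to the function $\phi(a,b,-)$. That function has mean zero. We sum over $(a,b)$; the points of $Z$ not lying over $N^\circ$ form a proportion $O(1/q)$. This gives
\[
A(f)=O(q^{-1/2})\|\phi\|.
\]

Suppose now that $f$ is not saturated. The formula $\tilde f(z,\tau)=e_{34}(\tau)f(z)$ defines a family on a dense open subset of $Z\times\A^1$. By invariance, $\tilde f$ and $f$ have images with the same closure. The mean of $\phi\circ\pi\tilde f$ is $A(f)+O(1/q)\|\phi\|$. Lemma~\ref{lm:expand} applied to $\tilde f$ therefore gives
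\[
A(f)=\sum_{\nu=1}^{31}\pm A(f_\nu)+O(q^{-1/2})\|\phi\|,
\]
where the $f_\nu$ are invariant and have images of dimension $\dim\pi f(Z)+r>\dim f(Z)$.

Apply Lemma~\ref{lm:expand} to the family consisting of the point $y$. Then keep replacing each non-saturated family by the $31$ families just obtained. The dimension of the image grows at each step, so after at most $\dim U$ rounds all the families are saturated. Their number and their complexity are bounded in terms of $V$. Adding up the estimates proves the lemma.
\end{proof}

\begin{theorem} \label{thm:criterion}
Let $a_0,a_1,b_0,b_1,c_0,c_1\in V$. Suppose that each of the eight triples $(a_i,b_j,c_l)$ equals $\pi(y)$ for some regular frame $y$. Then $\{a_0/a_1,b_0/b_1,c_0/c_1\}$ is torsion in $\KM_3(E)$.
\end{theorem}
\begin{proof}
It suffices to show that every homomorphism $\lambda\colon\KM_3(E)\to\R$ kills this symbol. Choose $q$ such that the eight frames are defined over $\F_q$ and $4Cq^{-1/2}<1$. The formula $\theta(a,b,c)=\lambda\{a,b,c\}$ defines an alternating function on $P_q^3$.

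This function satisfies \eqref{eq:relation}. Indeed, put $u_i=y_iy_{-i}$. By multilinearity the sum in \eqref{eq:relation} equals
\[
\pm2\lambda\{-u_1/u_4,\,-u_2/u_4,\,-u_3/u_4\},
\]
and a symbol whose entries add up to $1$ is zero \cite[Lemma~1.3]{Mi70}. Every function $\delta g$ also satisfies \eqref{eq:relation}, because $\delta\delta=0$.

Let $\Omega\subset P_q^3$ be the image of $U(\F_q)$. It is stable under permutations. Put
\[
M=\min_g\max_\Omega|\theta-\delta g|,
\]
where $g$ runs over the alternating functions on $P_q^2$. The minimum is attained, since $\Omega$ is finite. For a minimizing $g$, let $\psi$ be equal to $\theta-\delta g$ on $\Omega$ and to zero elsewhere. Put
\[
h(a,b)=\avg_c\psi(a,b,c),\qquad \phi=\psi-\delta h.
\]
Since $\psi$ is alternating, $\avg_b h(a,b)=0$. Hence $\avg_c\phi(a,b,c)=0$. We also have $\|\phi\|\le4M$. On $\Omega$ we have $\phi=\theta-\delta(g+h)$, so $\phi$ satisfies \eqref{eq:relation}. Lemma~\ref{lm:contract} and the minimality of $M$ give
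\[
M\le\max_\Omega|\phi|\le4Cq^{-1/2}M.
\]
Thus $M=0$, that is, $\theta=\delta g$ on $\Omega$. Finally,
\[
\lambda\{a_0/a_1,b_0/b_1,c_0/c_1\}=\sum_{i,j,l}(-1)^{i+j+l}\,\delta g(a_i,b_j,c_l)=0,
\]
because each term of $\delta g(a_i,b_j,c_l)$ is independent of one of the three indices.
\end{proof}

\section{Construction of regular frames}

In this section we build a single frame on $\PP^1\times\PP^1$ and carry it over to an arbitrary surface. Let $S=\b\!igoplus_n S_n$ be the graded ring with $S_n=\coh^0(\PP^1\times\PP^1,\struct(n,n))$. In affine coordinates, $S_n$ has the basis $u^iv^j$ with $0\le i,j\le n$. We say that a subspace $W\subset S_{24}$ \textit{generates} if $W\cdot S_{22}=S_{46}$. This is an open condition on a spanning tuple.

\begin{lemma} \label{lm:pencil}
Put $\Lambda=\langle 1,u^{24},v^{24},u^{24}v^{24}\rangle$ and
\begin{align*}
w_0&=u^{9}+v^{9}+u^{13}v^{24}+u^{24}v^{13}+uv+(uv)^{17},\\
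w_1&=u^{11}+v^{11}+u^{15}v^{24}+u^{24}v^{15}+(uv)^3+(uv)^{19}.
\end{align*}
Then $\Lambda+\langle w\rangle$ generates for every nonzero $w\in\langle w_0,w_1\rangle$.
\end{lemma}
\begin{proof}
The quotient $S_{46}/\Lambda\cdot S_{22}$ is spanned by the monomials
\[
p_t=u^{23}v^{23+t},\qquad p'_t=u^{23+t}v^{23},\qquad |t|\le23.
\]
We show that they lie in the image of $w\cdot S_{22}$. As $w$ is symmetric in $u$ and $v$, whenever $p_t$ lies in the image, so does $p'_t$.

Let $J=\{1,3,9,11,13,15,17,19\}$. Among the twelve monomials of $w_0$ and $w_1$, each element of $J$ occurs once as an exponent of $u$ and once as an exponent of $v$. All other exponents are $0$ or $24$. Fix $\varepsilon$ such that $w_\varepsilon$ has nonzero coefficient in $w$. The monomials $u^iv^j$ of $w_\varepsilon$ with $i\in J$ have $j=0,24,s,l$, for some $s\in\{1,3\}$ and $l\in\{17,19\}$.

For such a monomial and $1\le n\le23$, multiply $w$ by $u^{23-i}v^{23-n}\in S_{22}$. The chosen monomial gives $p_{j-n}$. Another monomial survives in the quotient only if its $v$-exponent is $n$. So $p_{j-n}$ lies in the image if $n\notin J$ or $n=j$. We obtain $p_t$ in the following cases.
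\begin{itemize}
\item $t=0$: take $j=n=s$.
\item $t\neq 0$ even: take $j=0$ or $j=24$. Then $n$ is even.
\item $t$ odd and $-19\le t\le15$: take $j=s$ if $t<0$ and $j=l$ if $t>0$. Then $n$ is even and $2\le n\le22$.
\item $t=-23,-21$: take $j=0$. Then $n=23,21$.
\item $t=17,19$: take $j=24$. Then $n=7,5$.
\end{itemize}
For $t=21,23$ take $j=24$, so that $n=3,1$ and $i\in\{13,15\}$. The only other monomial that can survive is $(uv)^n$, and it gives $p'_{n-i}$. Since $n-i$ is even, $p'_{n-i}$ already lies in the image.
\end{proof}

\begin{lemma} \label{lm:model}
There are nonzero elements $y_i\in S_{24}$, $i\in\{\pm1,\hdots,\pm4\}$, such that
\begin{enumerate}
\item $Q(y)=0$;
\item $\langle y_i,y_j,y_l,y_m,\sigma y_{-l}+\tau y_{-m}\rangle$ generates for all $i,j,l,m$ with distinct absolute values and all $(\sigma:\tau)\in\PP^1$;
\item $y_1,y_2,y_3$ have no common zero on $\PP^1\times\PP^1$.
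\end{enumerate}
\end{lemma}
\begin{proof}
Put $\alpha=u^{24}$ and $\beta=v^{24}$. For $a,b\in S_{24}$ define $y$ by
\[
(y_1,y_2,y_3,y_4)=(a,b,1,\beta),\qquad (y_{-1},y_{-2},y_{-3},y_{-4})=(0,0,\alpha\beta,-\alpha).
\]
Then $Q(y)=0$. Condition (2) for $(i,j,l,m)=(1,2,3,4)$ says that all the spaces
\[
\langle a,\,b,\,1,\,\beta,\,\sigma\alpha\beta-\tau\alpha\rangle
\]
generate. It is open in $(a,b)$. Take $a=\alpha\beta+\epsilon w_0$ and $b=\alpha+\epsilon w_1$. For $\epsilon\neq0$ the space above equals $\langle a,b,1,\beta,\sigma w_0-\tau w_1\rangle$. At $\epsilon=0$ the latter space generates for all $(\sigma:\tau)$, by Lemma~\ref{lm:pencil}. Since $\PP^1$ is proper, it does so for all but finitely many $\epsilon$. Exchanging $u$ and $v$ proves the same for $(i,j,l,m)=(1,2,3,-4)$. So both conditions hold for general $(a,b)$. Fix such a pair.

The orthogonal group $\mathrm O(Q)$ acts on tuples by linear substitutions. It has two components, and the reflection exchanging the indices $4$ and $-4$ lies outside the identity component. Consider the open set of those $\gamma\in\mathrm O(Q)$ for which $\gamma y$ satisfies (2) for $(1,2,3,4)$. It contains the identity and that reflection, so it is dense. Its translates by the signed permutations then have dense intersection. Hence a general $\gamma y$ satisfies (2) in full. Its entries are nonzero, because $y\neq0$.

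By (2) the tuple has no base points, so it defines a morphism from $\PP^1\times\PP^1$ to the quadric $Q=0$ in $\PP^7$. This quadric is homogeneous, and the locus $y_1=y_2=y_3=0$ has codimension three in it. A general translate of a surface misses this locus, which gives (3).
\end{proof}

\begin{lemma} \label{lm:transport}
Let $X$ be an integral projective surface over $k$, let $L$ be an ample line bundle, and put $R_0=\bigoplus_{n\ge0}\coh^0(X,L^{\otimes n})$. Suppose that we are given finitely many triples $(a,b,c)$ of sections of $L$, each without common zeros. Then there are a field $E\supset R_0$, a finite dimensional subspace $V\subset E$ and a power $N$ of $p$ such that each triple $(a^N,b^N,c^N)$ is the image under $\pi$ of a regular frame in $V$.
\end{lemma}
\begin{proof}
Place $\coh^0(X,L^{\otimes n})$ in degree $24n$, and let $y$ be as in Lemma~\ref{lm:model}. For a given triple, $R_0$ is finite over the polynomial ring $k[a,b,c]$, and $S$ is finite over the polynomial ring $k[y_1,y_2,y_3]$. Identify these two subrings. The ring $R_0\otimes_{k[a,b,c]}S$ is finite over $R_0$, and its spectrum surjects onto that of $R_0$. So it has a minimal prime, necessarily homogeneous, that lies over $(0)$. Replace $R_0$ by the quotient, and repeat with the next triple.

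We arrive at a graded domain $R$ that is a finite extension of $R_0$. For each triple there is a finite graded homomorphism $S\to R$ sending $(y_1,y_2,y_3)$ to $(a,b,c)$. It is injective, since both rings are three-dimensional domains. Choose a power $N$ of $p$ such that $R$ is generated in degrees at most $N$ for each of these $S$-module structures. Let $E$ be the fraction field of $R$, and put $V=R_{24N}$.

Let $W\subset S_{24}$ be a subspace that generates, and let $W^{[N]}$ be the space of $N$-th powers of its elements. If $n\ge47N$ and $0\le i\le n$, then
\[
\lfloor i/N\rfloor+\lfloor (n-i)/N\rfloor>n/N-2\ge45.
\]
So every bihomogeneous monomial in $S_n$ is divisible by the $N$-th power of a monomial in $S_{46}=W\cdot S_{22}$. Hence $S_n=W^{[N]}\cdot S_{n-24N}$ for $n\ge47N$. By the choice of $N$,
\[
R_{48N}=W^{[N]}\cdot V,\qquad\text{and in particular}\qquad V\cdot V=W^{[N]}\cdot V.
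\]
The field $k$ is perfect and $Q(y^N)=Q(y)^N=0$. Therefore the image of $(y_i^N)$ in $V^{\oplus8}$ is a regular frame.
\end{proof}

\section{Milnor $\mathrm{K}$-groups of a surface}

In this section we prove the results announced in the introduction. We first treat symbols whose divisors meet properly, and then reduce to that case by a polarization identity.

\begin{definition}
Three divisors on a smooth surface are \textit{in general position} if no two of their supports have a common component and the three supports have no common point.
\end{definition}

\begin{lemma} \label{lm:general}
Let $X$ be a smooth connected projective surface over $k$, and let $f_1,f_2,f_3\in k(X)^*$ have divisors in general position. Then $\{f_1,f_2,f_3\}$ is torsion.
\end{lemma}
\begin{proof}
Write $\operatorname{div}f_i=D_i^0-D_i^1$, with $D_i^0$ and $D_i^1$ effective and without common components. Choose an ample $L$ such that every $L(-D_i^0)$ is very ample. For $i=1,2,3$ in turn, choose a general curve $G_i\in|L(-D_i^0)|$. Then the three curves $\operatorname{supp}(\operatorname{div}f_i)\cup G_i$ are again in general position.

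Thus $f_1=a_0/a_1$, $f_2=b_0/b_1$ and $f_3=c_0/c_1$ for sections of $L$ with divisors $D_i^\varepsilon+G_i$, and none of the eight triples $(a_i,b_j,c_l)$ has a common zero. By Lemma~\ref{lm:transport} and Theorem~\ref{thm:criterion}, the symbol $\{f_1^N,f_2^N,f_3^N\}=N^3\{f_1,f_2,f_3\}$ becomes torsion in a field extension of $k(X)$. Hence $\{f_1,f_2,f_3\}$ is torsion.
\end{proof}

\begin{theorem} \label{thm:main}
Let $F$ be a field of transcendence degree at most two over $\F_p$. Then $\KM_n(F)$ is torsion for $n\ge3$.
\end{theorem}
\begin{proof}
It suffices to treat a symbol $\{f_1,f_2,f_3\}$. We may pass to a finitely generated subfield and then to an extension of it. By resolution of surfaces we may thus assume that $F=k(X)$, with $X$ a smooth connected projective surface over $k$. Let $E_1,\hdots,E_m$ be the components of the divisors $D_i=\operatorname{div}f_i$. After blowing up, no three of them have a common point. We regard the symbol as an alternating trilinear function of three principal divisors, with values in $\KM_3(F)\otimes\Q$.

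Put $\theta_0(E_a)=E_a$. For $n=1,2,3$ let $\theta_n(E_a)$ be a difference of two irreducible very ample curves that is linearly equivalent to $E_a$. We choose these curves general, so that they and the $E_a$ are all distinct and no three of them have a common point. Extend $\theta_n$ linearly. Let $e_0,\hdots,e_3$ be the standard basis of $\Z^4$. For $c,c',c''\in\Z^4$ put $\theta_c=\sum c_n\theta_n$ and
\[
\Phi(c,c',c'')=\{\theta_cD_1,\,\theta_{c'}D_2,\,\theta_{c''}D_3\}.
\]
The three divisors here are principal. We claim that $\Phi(c,c',c'')=0$ in each of the following cases.
\begin{enumerate}
\item The arguments are three distinct basis vectors.
\item Two arguments equal $e_i-e_j$ and the third equals $e_l$, with $i,j,l$ distinct.
\item $c=c'=c''$ and $\sum c_n=0$.
\end{enumerate}
Case (1) is Lemma~\ref{lm:general}. If $\sum c_n=0$, then each $\theta_cE_a$ is principal. So in cases (2) and (3) we may expand the equal arguments in terms of the divisors $\theta_cE_a$. A term with a repeated index $a$ vanishes because the symbol is alternating. The other terms vanish by Lemma~\ref{lm:general}.

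By (1), the cubic form $\Phi(c,c,c)$ has the shape
\[
\sum_i\alpha_ic_i^3+\sum_{i\neq l}\beta_{il}c_i^2c_l.
\]
Adding the three identities in (2) and using (1), we get $\beta_{il}+\beta_{jl}=0$ for distinct $i,j,l$. There are three indices other than $l$, so all the $\beta_{il}$ vanish. Now (3) with $c=e_i-e_j$ shows that all the $\alpha_i$ are equal, and (3) with $c=(1,1,-2,0)$ gives $6\alpha_0=0$. Since $\alpha_0=\{f_1,f_2,f_3\}$, the theorem follows.
\end{proof}

\begin{theorem} \label{thm:integral}
Let $F$ be a field of transcendence degree at most two over $\F_p$. Then $\KM_n(F)=0$ for $n\ge4$. If $F$ is the function field of a smooth projective surface $X$ over a finite field, then $\coh^3(X,\Z(3))$ and the kernel of the tame symbol on $\KM_3(F)$ are finite.
\end{theorem}
\begin{proof}
It suffices to treat $n=4$. The group $\KM_4(F)$ is torsion by Theorem~\ref{thm:main}, and it has no $p$-torsion \cite{Iz91}. Let $\ell\neq p$. By the norm residue theorem \cite{V11}, its $\ell$-primary part is a quotient of the Galois cohomology group $\coh^3(F,\Q_\ell/\Z_\ell(4))$. Let $F'=Fk$ and $G=\operatorname{Gal}(F'/F)$. The field $F'$ has cohomological dimension at most two and $G$ is a closed subgroup of $\widehat\Z$. So this cohomology group equals
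\[
\coh^1\big(G,\KM_2(F')\otimes\Q_\ell/\Z_\ell(2)\big).
\]

It vanishes by the following argument of Tate. We may assume that $\ell$ divides the order of $G$. Then a topological generator $\sigma$ of $G$ acts on $\Z_\ell(2)$ by a unit of infinite order. It acts with finite order on every finitely generated $G$-submodule $M\subset\KM_2(F')$. Hence $\sigma-1$ is surjective on $M\otimes\Q_\ell/\Z_\ell(2)$, and we pass to the colimit over $M$.

Now let $X$ be a smooth projective surface. The group $\coh^3(X,\Z(3))$ is torsion by Corollary~\ref{cor:chow}, whose proof below uses only Theorem~\ref{thm:main}. So it is a quotient of $\coh^2(X,\Q/\Z(3))$. The $p$-primary part of the latter group is zero \cite{GL00}. Its prime-to-$p$ part agrees with \'etale cohomology \cite{V11} and is finite by \cite[Th\'eor\`eme~2]{CTSS83}.

Finally, the coniveau spectral sequence shows that $\coh^3(X,\Z(3))$ surjects onto the kernel of the tame symbol. Indeed, the only possible obstruction lies in a quotient of $\bigoplus_{x\in X^{(2)}}\coh^0(\kappa(x),\Z(1))=0$.
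\end{proof}

We will use the theorem of G.~Harder \cite{Ha77} that $\mathrm K_n$ of a global function field is torsion for $n\ge2$. It implies that $\coh^*(K,\Q(j))=0$ for $j\ge2$ and every field $K$ of transcendence degree at most one over $\F_p$.

\begin{proof}[Proof of Corollary~\ref{cor:chow}]
We have $\mathrm{CH}^{d+j}(X,j+2)=\coh^{2d+j-2}(X,\Z(d+j))$. In the coniveau spectral sequence with rational coefficients, a point $x$ of dimension $s$ contributes a subquotient of $\coh^{2s+j-2}(\kappa(x),\Q(s+j))$. For $s>2$ this group is zero, because the degree exceeds the weight. For $s=2$ it is $\KM_{j+2}(\kappa(x))\otimes\Q$, which is zero by Theorem~\ref{thm:main}. For $s=1$ it is zero by Harder's theorem. For $s=0$ it is zero because $\kappa(x)$ is finite.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:homotopy}]
(1) The kernel of $\KMW_n(F)\to\KM_n(F)$ is the power $I^{n+1}(F)$ of the fundamental ideal of the Witt ring \cite{Mor04}. The field $F$ is $C_3$, so quadratic forms over $F$ of dimension greater than $8$ are isotropic. Hence $I^4(F)=0$, and $\KMW_n(F)=\KM_n(F)$ for $n\ge3$.

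(2) Since $-1$ is a sum of squares in $K$, the rationalization of $\SH(K)$ is the category of rational motives \cite[\S16]{CD19}. By Poincar\'e duality the group in question, tensored with $\Q$, is $\coh^{l+1}(C,\Q(l+1))$. The generic points of $C$ contribute $\KM_{l+1}\otimes\Q$ of their residue fields, which vanishes by Theorem~\ref{thm:main}. A closed point $x$ contributes $\coh^{l-1}(\kappa(x),\Q(l))$, which vanishes by Harder's theorem.
\end{proof}

\appendix

\section{Counting points in bounded families}

In this section we record the form of the Lang--Weil estimate used in Section~3.

\begin{definition}
An embedded variety, or a morphism of such varieties, has \textit{complexity at most $c$} if it is described in ambient spaces of dimension at most $c$ by at most $c$ equations and inequations of degree at most $c$.
\end{definition}

Objects of complexity at most $c$ are the fibers of finitely many families of finite type over $\F_p$. By the constructibility theorems of \cite[\S9]{EGA} and noetherian induction, the following operations raise complexity by a bounded amount: forming fiber products, fibers, geometric irreducible components and closures of images, and passing to a dense open subset of the base over which a constructible property of the generic fiber persists.

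By \cite{LW54}, a geometrically irreducible $\F_q$-variety of dimension $n$ and bounded complexity has $q^n+O(q^{n-1/2})$ rational points. An arbitrary one of dimension at most $n$ has $O(q^n)$ rational points.

\begin{lemma} \label{lm:count}
Let $g\colon Z\to N$ be a morphism of $\F_q$-varieties of complexity at most $c$, with $N$ geometrically irreducible and $Z$ of pure dimension $n$. Suppose that each geometric irreducible component of $Z$ dominates $N$ with geometrically irreducible generic fiber. Then for $q$ large in terms of $c$ and every $\phi\colon N(\F_q)\to\R$,
\[
\sum_{z\in Z(\F_q)}\phi(g(z))=\#Z(\F_q)\cdot\avg_{N(\F_q)}\phi+O_c(q^{n-1/2})\|\phi\|.
\]
\end{lemma}
\begin{proof}
Only $O(q^{n-1})$ rational points lie on two geometric components, and this includes all rational points on components not defined over $\F_q$. So we may assume that $Z$ is geometrically irreducible. There is a dense open subset $N^\circ\subset N$ of bounded complexity over which the fibers are geometrically irreducible of dimension $n-\dim N$. Each fiber over $N^\circ(\F_q)$ has $q^{n-\dim N}(1+O(q^{-1/2}))$ rational points. The complements of $N^\circ$ and of $g^{-1}(N^\circ)$ contain a proportion $O(1/q)$ of the rational points of $N$ and of $Z$. The estimate follows.
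\end{proof}

\end{document}
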